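# Coded caching with optimal load and almost polynomial subpacketization

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed memory ratio, we construct placement delivery arrays for $K$ users with load arbitrarily close to optimal and subpacketization at most $K^{\lambda(K)}$, where $\lambda(K)=(\log^*K)^{2\log^*K}$ grows more slowly than every iterated logarithm. The construction also improves the bound $n^{\Omega(1/\log\log n)}$, due to Fischer et al. (2002), on the number of linear-size induced matchings in a Ruzsa–Szemerédi graph. We give new load bounds for polynomial and linear subpacketization. We also determine the least subpacketization at optimal load in the framework of Cheng, Wang, Zhong and Wang.

## 1. Introduction

Logarithms are binary and $[n]=\{1,\dots,n\}$. We write $\log^{(r)}$ for the $r$-fold logarithm, and $\log^*K$ for the least $r$ with $\log^{(r)}K\le1$.

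A *placement delivery array* (PDA) [2] is an $F\times K$ array filled with stars and $S$ other symbols. Each column has $Z$ stars, and the following condition holds:

> If two distinct cells $(f,k)$ and $(f',k')$ hold the same symbol, then $(f,k')$ and $(f',k)$ are stars.

A PDA gives a caching scheme for $K$ users with memory ratio $\mu=Z/F$, load $R=S/F$ and subpacketization $F$. Replacing entries by stars preserves the condition. In constructions it therefore suffices to bound the number of stars in each column from above.

Every PDA satisfies $R\ge K(1-\mu)/(1+K\mu)$ [3]. The optimal load for large $K$ is thus $(1-\mu)/\mu$. Maddah-Ali and Niesen [1] attain it with $F=2^{\Theta(K)}$.

### Previous results

**Constant load.** Shangguan, Zhang and Ge [4] obtained $F=\exp(O(K^{1/t}))$ for each fixed $t$, and showed that $F=\Theta(K)$ is impossible. Cheng, Wang, Zhong and Wang [5] improved their scheme. For
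$$K=\tbinom mt q^t,\qquad \mu=1-(1-1/q)^t,\tag{1}$$
they achieve $R=(q-1)^t$ with $F=q^{m-1}$. Given a suitable MDS code, they also achieve $R=q^t-1$ with $F=q^{m-t}$. Within their framework they prove that $R\ge(q-1)^t$, and that equality forces $F\ge q^{m-t}$. Later extensions such as [6] allow more memory ratios, but $F$ remains exponential in $m$. See [7] for a comparison of known schemes.

**Ruzsa–Szemerédi graphs.** A stronger benchmark comes from graph theory. Goel, Kapralov and Khanna [9], refining Fischer et al. [8], construct bipartite graphs with $n$ vertices per side whose edges split into $n^{\Omega_\varepsilon(1/\log\log n)}$ induced matchings of size $(\frac12-\varepsilon)n$. This exponent was still recorded as the best known in October 2026 [10]. Taking the matchings as users gives PDAs with $\mu=\frac12+\varepsilon$, $R\le1$ and $F=K^{O(\log\log K)}$.

**Linear subpacketization.** Shanmugam, Tulino and Dimakis [11] use the graphs of Alon, Moitra and Sudakov [12]. With optimized parameters, these give $F=K$, $\mu=o(1)$ and $R=K^{O(1/\log\log K)}$.

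### New results

Put $\lambda(K)=(\log^*K)^{2\log^*K}$. Then $\lambda(K)=o(\log^{(r)}K)$ for every fixed $r$.

**Theorem 1.** Fix $\mu\in(0,1)$, $\varepsilon>0$ and an integer $r\ge1$. For all sufficiently large $K$, each of the following is achieved by a PDA with $K$ users and memory ratio at most $\mu$.

- **(a)** $R\le\frac{1-\mu}{\mu}+\varepsilon$ and $F\le K^{\lambda(K)}$.
- **(b)** $R\le\log^{(r)}K$ and $F\le K^{C}$, where $C=C(\mu,r)$.
- **(c)** $R\le\exp\big(O((\log K)^{4/5}(\log\log K)^2)\big)$ and $F\le K$.

At the parameters (1), with $q,t\ge2$ fixed, part (a) lowers the subpacketization of [5] from $q^{m-1}$ to $m^{O(\lambda(K))}$. At the same time it divides the load by almost $q^t-(q-1)^t$.

**Theorem 2.** For fixed $\varepsilon>0$ and all sufficiently large $n$, there is a bipartite graph with $n$ vertices per side whose edges split into at least $n^{1/\lambda(n)}$ induced matchings, each of size at least $(\frac12-\varepsilon)n$.

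**Theorem 3.** Let $q\ge2$ and $0<t<m$. In the framework of [5] with $K=\binom mtq^t$, load $(q-1)^t$ forces $F\ge q^{m-1}$. Hence the minimum subpacketization at that load is exactly $q^{m-1}$.

Theorems 1 and 2 are asymptotic, and their constants are large. We do not settle whether constant load is possible with strictly polynomial $F$.

### Idea of the main construction

In [8, 9], a vertex is an array of $\Theta(\log K)$ counters, and each user increments the counters named by its codeword. For the increments to preserve the uniform distribution approximately, each counter needs $\Theta(\log\log K)$ bits.

Bounded counters would suffice if only a hidden random sample of about $\sqrt{\log K}$ counters were incremented. The difficulty is that another user's codeword may agree with ours on the whole sample.

We add registers that make one endpoint of the edge statistically atypical for every such user, and each user discards its atypical vertices. The registers use arithmetic coding. They only need to test the *first* position where two words differ, so one register can serve $m$ positions at once.

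The resulting sample is too large by a factor polynomial in $m$. We therefore repeat the step with $m$ replaced by $\log m$, using concatenated codes. After about $\log^*K$ steps, small counters suffice.

## 2. Selectors give PDAs

For a random element $Y$ of a finite set $\Omega$, let $\chi^2(Y)=|\Omega|\sum_y\Pr[Y=y]^2-1$. By Cauchy–Schwarz, a subset of density $\gamma$ has probability at most $\gamma+\sqrt{\gamma\chi^2(Y)}$.

**Definition.** A *$(K,\delta,\chi)$-selector* is a finite set $\Omega$ with subsets $A_j\subseteq\Omega$ and functions $g_j:\Omega\to\mathbb R$, for $j\in[K]$. For every $k\in[K]$ and $\theta\in[0,1]$, we require a random pair $(X,Y)\in\Omega^2$ with two properties.

- **(S1)** $X$ is uniform and $\chi^2(Y)\le\chi$.
- **(S2)** With probability at least $1-\delta$, we have $X,Y\in A_k$ and, simultaneously for all $j$ with $X,Y\in A_j$,
$$\big|g_j(Y)-g_j(X)-\theta\,\mathbf 1[j=k]\big|\le\delta .$$

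Sections 3 and 4 prove the following.

**Proposition 4.** Fix $\delta\in(0,1)$ and $r\ge1$. For large $K$ there exist:

- **(a)** a $(K,\delta,\delta^2)$-selector with $\log|\Omega|\le h^{(1+o(1))h}\log K$, where $h=\log^*K+1$;
- **(b)** a $(K,\delta,\chi)$-selector with $\log|\Omega|=O_{\delta,r}(\log K)$ and $\chi=o(\log^{(r)}K)$.

**Lemma 5.** Let $1\le a<T$ and $J\ge1$ be integers, and let $\chi>0$. Put $\delta=1/(TJ)$ and $\rho=\lceil\chi/\delta^2\rceil$. A $(K,\delta,\chi)$-selector yields a PDA with $K$ users and
$$F=aTJ|\Omega|,\qquad \frac ZF\le\frac aT+\frac{5T}J,\qquad R\le\rho\,\frac{T-a}a .$$

*Proof.* Let $\Omega'=\Omega\times\mathbb Z_{TJ}$ and $n=|\Omega'|$. Cut $\mathbb Z_{TJ}$ into $T$ consecutive intervals of length $J$, indexed by $\mathbb Z_T$. Define the label $\ell_j(x,o)$ as the index of the interval containing $\lfloor TJg_j(x)\rfloor+o$. Leave the label undefined if $x\notin A_j$ or if this point is an endpoint of its interval.

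Call $(x,y)\in\Omega'^2$ *$(k,d)$-good* if:

- $\ell_k(x)$ and $\ell_k(y)$ are defined and $\ell_k(y)=\ell_k(x)+d$;
- $\ell_j(x)=\ell_j(y)$ for every $j\ne k$ for which both labels are defined.

For $0\le d<T$, take the pair $(X,Y)$ for $k$ and $\theta=d/T$, and an independent uniform $o\in\mathbb Z_{TJ}$. By (S2), the pair $((X,o),(Y,o))$ is good with probability at least $1-\delta-4/J$.

Join $x\in\Omega'$ to $(y,i)\in\Omega'\times[\rho]$ whenever $(x,y)$ is $(k,d)$-good. Let $C$ be a minimum vertex cover of this bipartite graph, so that $|C|\le n$. Choosing $i$ uniformly and using (S1), we get
$$1-\delta-4/J\le |C|/n+\sqrt{\chi/\rho}\le |C|/n+\delta .$$
By König's theorem, the graph has a matching $M_{k,d}$ of size at least $(1-5/J)n$.

Fix $I\subset\mathbb Z_T$ of size $a$, and index the rows by $(x,\alpha)\in\Omega'\times I$. In column $k$, this row receives the symbol $(y,i,\beta)$ if $\beta=\ell_k(x)$ is defined, $\beta\notin I$, and $M_{k,\alpha-\beta}$ matches $x$ to $(y,i)$. Otherwise it receives a star.

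Such an entry has $\ell_k(y)=\alpha\in I$. The symbol and the column therefore determine $\alpha$, and then $x$, so no symbol repeats in a column. If the same symbol occurs in a column $j\ne k$, then $\ell_j(y)\in I$. By goodness, $\ell_j(x)$ is undefined or lies in $I$, so row $(x,\alpha)$ has a star in column $j$. This is the PDA condition.

For each $k$, at most $an/T$ points have a label in $I$. At most $5Tn/J$ points are missed by one of the matchings $M_{k,d}$, and these include all unlabelled points. There are at most $\rho n(T-a)$ symbols. The bounds follow. ∎

**Proof of Theorem 1(a) and (b).** Choose $a/T<\mu$ with $(T-a)/a\le(1-\mu)/\mu+\varepsilon$. Then choose $J$ with $a/T+5T/J\le\mu$. Apply Lemma 5 to the two selectors of Proposition 4. For the first, $\rho=1$. For the second, $\rho=o(\log^{(r)}K)$. ∎

**Proof of Theorem 2.** Take $K=\lceil n^{1/\lambda(n)}\rceil$, $T=2$, $a=1$ and $J=\lceil20/\varepsilon\rceil$. Proposition 4(a) and Lemma 5 give a PDA with $S\le F=n^{o(1)}$ and at least $(1-\varepsilon)F/2$ symbols in each column.

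Join each row to the symbols it contains. The columns split this graph into $K$ matchings. Suppose an edge $(f,s)$ comes from column $j$, and $s$ also occurs in a column $k\ne j$. Then $(f,k)$ is a star, so the matching of column $k$ does not cover $f$. Hence every matching is induced. Take $\lfloor n/F\rfloor$ disjoint copies, merge corresponding matchings, and add isolated vertices. ∎

## 3. The register

In Sections 3 and 4, $Q\ge10$ is an integer and
$$q=Q^3,\qquad p=(1-1/Q)^2 .$$
Unsubscripted $O(\cdot)$ constants in these sections are absolute.

**Lemma 6.** Let $m,G\ge1$ be integers and put $D=mQ^3G$. There are a finite set $\Gamma$ with
$$\log|\Gamma|=O\big(Q^3(m\log Q+\log G)\big)$$
and functions $\phi_{t,v}:\Gamma\to[0,1]$, for $t\in[m]$ and $v\in[q]^m$, with the following property. For each $v$ there are jointly distributed $X,Y\in\Gamma$, $\xi\in\{0,1\}$ and $\eta_1,\dots,\eta_m\ge0$ such that:

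- **(R1)** $X$ and $Y$ are each uniform.
- **(R2)** $\mathbb E\xi=p/G$ and $\mathbb E[\xi\mid Y]\le1/G$.
- **(R3)** For every $t$, and every $v'$ agreeing with $v$ in positions $1,\dots,t-1$,
$$\Big|D\big(\phi_{t,v'}(Y)-\phi_{t,v'}(X)\big)-(1-G\xi)\,\mathbf 1[v'_t=v_t]\Big|\le\eta_t .$$
- **(R4)** $\mathbb E\eta_t=O(1/Q)$ and $\mathbb E\eta_t^2=O(G)$.

*Proof.* We first work with continuous states $(s,z)$, where $s\in\{0,\dots,QG-1\}$ and $z\in[0,1)^q$. Put $\tau=s/D$, so that $0\le\tau\le1/(mQ^2)$.

**Expansion.** Fix $v$. For $c\in[q]$ and $t\in[m]$, cut $[0,1)$ into $Q$ half-open intervals at the points
$$l/Q+\tau\,\mathbf 1[v_t=c],\qquad l=1,\dots,Q-1 .$$
All the lengths lie between $1/(2Q)$ and $2/Q$.

Set $z_{c,1}=z_c$. Let $\omega_{c,t}\in[Q]$ be the index of the interval $[\alpha,\alpha+\beta)$ of this partition that contains $z_{c,t}$. Define $z_{c,t+1}\in[0,1)$ by
$$z_{c,t}=\alpha+\beta z_{c,t+1}.\tag{2}$$
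Put $\zeta=(z_{c,m+1})_{c\in[q]}$, and define
$$\phi_{t,v}(s,z)=z_{v_t,t}.$$
The function $z_{c,t}$ depends on $v$ only through $v_1,\dots,v_{t-1}$. For $v'$ as in (R3), we therefore have $\phi_{t,v'}=z_{v'_t,t}$, where the right side is computed using $v$.

For each $s$, the map $z\mapsto(\omega,\zeta)$ is a bijection onto $[Q]^{q\times m}\times[0,1)^q$. Let $\nu$ be the law of $(s,\omega,\zeta)$ when $(s,z)$ is uniform. Its density with respect to the uniform law is the product of the $qm$ numbers $Q\beta$. Only $m$ of the partitions are perturbed, so this density is at least
$$(1-Q\tau)^m\ge1-1/Q.\tag{3}$$

**Coupling.** Define a *move* as follows. Choose $(\omega,\zeta)$ uniformly, and independently choose $a\in\{0,\dots,(Q-1)G-1\}$ uniformly. Choose a uniform edge $(s,s')$ of the directed cycle
$$a\to a+1\to\dots\to a+G-1\to a .$$
Set $\xi=1$ if this is the last edge, and $\xi=0$ otherwise. Thus $s'-s=1-G\xi$. Let $X$ and $Y$ be the states with coordinates $(s,\omega,\zeta)$ and $(s',\omega,\zeta)$.

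These two triples have a common law $\nu_0$, of density at most $(1-1/Q)^{-1}$. By (3), $p\nu_0\le\nu$.

With probability $p$, make a move. Otherwise set $\xi=0$ and draw $X=Y$ from $(\nu-p\nu_0)/(1-p)$. This gives (R1) and $\mathbb E\xi=p/G$.

When $\xi=1$ we have $s'=a$. The measure $\Pr[\xi=1,\,Y\in\cdot\,]$ therefore has density at most $(p/G)(1-1/Q)^{-1}$ in these coordinates. By (3) it is at most $\nu/G$, which proves (R2).

**Drift.** Hold $(\omega,\zeta)$ fixed and treat $\tau\in[0,1/(mQ^2)]$ as a real variable. Differentiating (2) gives
$$\dot z_{c,t}=\kappa+\beta\dot z_{c,t+1},\qquad \dot z_{c,m+1}=0 .$$
If $v_t\ne c$, then $\kappa=0$. If $v_t=c$, then $\kappa$ equals $z_{c,t+1}$ on the first interval, $1-z_{c,t+1}$ on the last, and $1$ on all the others.

Downward induction on $t$ gives $0\le\dot z_{c,t}\le2$. Hence, for every $c$,
$$\big|\dot z_{c,t}-\mathbf 1[v_t=c]\big|\le4/Q+\iota_t,\qquad \iota_t=\mathbf 1\big[\omega_{v_t,t}\in\{1,Q\}\big].$$
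Integrating shows that (R3) holds with $\eta_t=|1-G\xi|(4/Q+\iota_t)$ on a move, and $\eta_t=1$ otherwise.

Conditioned on a move, $\iota_t$ is independent of $\xi$ and has mean $2/Q$, while $\mathbb E|1-G\xi|\le2$ and $\mathbb E(1-G\xi)^2\le G$. Also $1-p\le2/Q$. This proves (R4).

**Rounding.** Round each $z_c$ down to a multiple of $1/M$, where $M=(2Q)^mD^2Q^4$. Let $\Gamma$ be the set of the $QGM^q$ rounded states, and restrict the functions $\phi_{t,v}$ to it. Properties (R1) and (R2) are preserved.

For fixed $s$, the map $z_c\mapsto z_{c,t}\in[0,1)$ has at most $Q^m$ affine pieces, each of slope at most $(2Q)^m$. Rounding a uniform state thus changes $z_{c,t}$ by at most $2(2Q)^m/M$ in expectation.

Let $e_t$ be the largest such change over $c$ for $X$, plus the largest for $Y$. Then $e_t\le2$ and $\mathbb Ee_t\le4/(QD^2)$. Adding $De_t$ to $\eta_t$ restores (R3) and preserves (R4). ∎

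## 4. Proof of Proposition 4

Take $h=\log^*K+1$ for part (a), and $h=r+2$ for part (b). Put $Q=\lceil C_0h/\delta\rceil$, where $C_0\ge10$ is a sufficiently large absolute constant. In particular $p^{-h}\le2$.

### 4.1 A tree of words

For every $b\ge1$ there is a code $[q]^b\to[q]^{2Qb}$ in which distinct messages have codewords agreeing in fewer than $2b$ positions. Indeed, the fraction of words agreeing with a given word in at least $2b$ positions is at most
$$\binom{2Qb}{2b}q^{-2b}\le(eQ/q)^{2b}<q^{-b},$$
so the codewords can be chosen greedily.

Let $m_0$ be the least power of two that is at least $\log K$. For $1\le i\le h$, let $m_i\in\{1,2,4,\dots\}$ be least with $m_i\ge\log m_{i-1}$. Put $m_{h+1}=1$. By induction,
$$m_i\le4\log^{(i+1)}K\quad\text{whenever }\log^{(i+1)}K\ge2.\tag{4}$$
In part (a), the last such $i$ has $m_i\le8$ and $i\le h-3$, so $m_h=1$.

For $0\le i\le h$, put $b_i=m_i/m_{i+1}$ and $d_i=2Qb_i$. Take a rooted tree in which each node of depth $i$ has $d_i$ children, with the leaves at depth $h+1$. The number $n_i$ of nodes of depth $i$ satisfies
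$$n_im_i=(2Q)^im_0.\tag{5}$$

Each user $k$ assigns a word $v(k,u)\in[q]^{m_i}$ to each node $u$ of depth $i$. At the root, the users take distinct words. At a node of depth $i\le h$, split the word into $m_{i+1}$ consecutive blocks of length $b_i$, and encode each block by the code above. The $l$-th child receives the $l$-th letters of these codewords, in order.

For users $j\ne k$, let $t_0$ be the first position where their root words differ, and put $t_{i+1}=\lceil t_i/b_i\rceil$. Call a node of depth $i$ *tied* if its two words agree at position $t_i$. The root is not tied, and the construction gives two facts.

- **(T1)** At every node of depth $i$, the two words agree before position $t_i$.
- **(T2)** At most a $1/Q$ fraction of the children of an untied node are tied.

### 4.2 Sampling rates

Put $W_i=(m_iQ)^5$ and $\sigma_1=n_1$. Define recursively
$$w_i=\frac{\sigma_i}{\sqrt{n_i}},\qquad G_i=\Big\lfloor\frac{w_i}{W_i}\Big\rfloor,\qquad V_i=\frac{w_i}{G_i},\qquad \sigma_{i+1}=\frac{p\,d_i\sigma_i}{G_i}.$$
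We claim that for large $K$,
$$W_i\le w_i\le(m_{i-1}Q)^6\qquad(1\le i\le h+1).\tag{6}$$
For $i=1$ this holds because $w_1^2=2Qm_0/m_1$, $m_1\le2\log m_0$ and $Q=O_{\delta,r}(\log^*K)$. If it holds for $i$, then $G_i\ge1$ and
$$W_i\le V_i\le2W_i,\qquad w_{i+1}=p\sqrt{d_i}\,V_i.\tag{7}$$
Since $1\le p\sqrt{d_i}\le\sqrt{2Qm_i}$ and $W_{i+1}\le W_i$, it holds for $i+1$.

In particular, $\log G_i\le6m_i+6\log Q$ for $i\le h$.

### 4.3 The selector

Let $B\ge Q$ be an integer, to be chosen in Section 4.5. A point $x\in\Omega$ consists of:

- a register $x_u\in\Gamma_i$ at each node $u$ of depth $i\in[h]$, where $\Gamma_i$ and $D_i$ come from Lemma 6 with parameters $m_i,G_i$;
- counters $x_u(1),\dots,x_u(q)\in[B]$ at each leaf $u$.

By (5) and the bound on $\log G_i$,
$$\log|\Omega|=O\big(Q^3(2Q)^{h+1}\log B\,\log K\big).\tag{8}$$

Words at the leaves are single letters, so we may define
$$g_j(x)=\frac1{\sigma_{h+1}}\sum_{u\text{ leaf}}x_u\big(v(j,u)\big).$$
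For $i\in[h]$ and $t\in[m_i]$, put
$$\Phi_{i,t,j}(x)=\sum_{u\text{ of depth }i}\phi_{t,v(j,u)}(x_u).$$
Let $A_j$ be the set of $x$ for which every $\Phi_{i,t,j}(x)$ is within $\sqrt{n_im_iQ}$ of its mean over $\Omega$. Membership depends only on the registers. By Chebyshev's inequality and a union bound, $A_j$ has density at least $1-h/Q$.

**The pair $(X,Y)$.** Fix $k$ and $\theta$. Independently at every node $u$ of depth in $[h]$, draw $(X_u^*,Y_u,\xi_u,(\eta_{u,t})_t)$ from Lemma 6 for the word $v(k,u)$.

Call a non-root node *active* if $\xi=1$ at all its proper ancestors other than the root. At nodes with registers, set $X_u=X_u^*$ if $u$ is active, and $X_u=Y_u$ otherwise.

*Mark* each active leaf independently with probability $\theta$. Choose all the counters of $X$ independently and uniformly. The counters of $Y$ are the same, except at marked leaves. At a marked leaf $u$, counter number $v(k,u)$ increases by one, unless it already equals $B$.

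The registers of $Y$ are independent and uniform. Given all the choices at smaller depths, so are the registers of $X$ at depth $i$. Hence $X$ is uniform on $\Omega$, and $X,Y\in A_k$ with probability at least $1-2h/Q$.

### 4.4 Proof of (S2)

Let $U_i$ be the set of active nodes of depth $i$. Then $|U_1|=\sigma_1$ and $|U_{i+1}|=d_i\sum_{u\in U_i}\xi_u$.

Condition on all the choices at depths less than $i$, and suppose $|U_i|\le2\sigma_i$. We have $\sigma_i/G_i\ge W_i$. By (R2), (R4) and Chebyshev's inequality, each of the estimates
$$\Big|\sum_{u\in U_i}\xi_u-\frac{p|U_i|}{G_i}\Big|\le\frac{\sigma_i}{QG_i},\qquad \sum_{u\in U_i}\eta_{u,t}=O(\sigma_i/Q)\quad(t\in[m_i])\tag{9}$$
fails with probability $O(Q^2/W_i)$. So all of them hold with probability $1-O(1/Q)$.

The first estimate shows that $|U_{i+1}|/\sigma_{i+1}$ is within $2/Q$ of $|U_i|/\sigma_i$. By induction, there is an event $\mathcal E$ of probability $1-O(h/Q)$ on which (9) holds for all $i\le h$ and
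$$\big||U_i|/\sigma_i-1\big|\le2h/Q\qquad(i\le h+1).\tag{10}$$
The event $\mathcal E$ does not refer to any user other than $k$.

**The user $k$.** Given $U_{h+1}$, the variable $\sigma_{h+1}(g_k(Y)-g_k(X))$ is binomial with parameters $|U_{h+1}|$ and $\theta(1-1/B)$. We have $B\ge Q$ and $\sigma_{h+1}\ge Q^5$. By (10) and Chebyshev's inequality,
$$g_k(Y)-g_k(X)=\theta+O(h/Q)$$
with probability $1-O(h/Q)$.

**All other users.** Assume $\mathcal E$, and take any $j\ne k$ with $X,Y\in A_j$. The following argument is deterministic, so no union bound over users is needed.

Let $N_i$ be the number of tied active nodes of depth $i$. For $i\le h$, let $N_i'$ be the number of these with $\xi_u=1$.

By (T1), we may apply (R3) with $t=t_i$ and $v'=v(j,u)$ at every $u\in U_i$. Inactive nodes have $X_u=Y_u$. Summing and using (9),
$$|N_i-G_iN_i'|\le D_i\,\big|\Phi_{i,t_i,j}(Y)-\Phi_{i,t_i,j}(X)\big|+O(\sigma_i/Q).$$
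Since $X,Y\in A_j$, the first term on the right is at most
$$2D_i\sqrt{n_im_iQ}=2m_i^{3/2}Q^{7/2}G_i\sqrt{n_i}\le\frac{2m_i^{3/2}Q^{7/2}\sigma_i}{W_i}\le\frac{2\sigma_i}Q .$$
Thus $G_iN_i'\le N_i+O(\sigma_i/Q)$.

By (T2), $N_{i+1}\le d_iN_i'+|U_{i+1}|/Q$. Therefore
$$\frac{N_{i+1}}{\sigma_{i+1}}\le\frac1p\cdot\frac{N_i}{\sigma_i}+O(1/Q).$$
Also $N_1/\sigma_1\le1/Q$, by (T2) at the root. Since $p^{-h}\le2$, we obtain $N_{h+1}/\sigma_{h+1}=O(h/Q)$.

A counter appearing in $g_j$ can change only at a tied active leaf. Hence
$$0\le g_j(Y)-g_j(X)=O(h/Q).$$
All the errors and failure probabilities are $O(h/Q)$, so (S2) holds once $C_0$ is large enough.

### 4.5 Proof of (S1)

It remains to bound $\chi^2(Y)$. We use the standard second-moment computation for mixtures. Condition on the registers of $Y$, which are uniform.

Given the set $\mathcal M$ of marked leaves, the counters of $Y$ have density $\prod_{u\in\mathcal M}f\big(y_u(v(k,u))\big)$ with respect to the uniform law. Here $f(1)=0$, $f(B)=2$ and $f=1$ elsewhere. The function $f$ has mean $1$ and mean square $1+2/B$. Consequently
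$$1+\chi^2(Y)=\mathbb E\,(1+2/B)^{|\mathcal M\cap\mathcal M'|},$$
where $\mathcal M$ and $\mathcal M'$ are conditionally independent copies given the registers of $Y$.

Under this conditioning the $\xi_u$ remain independent, and by (R2) those of depth $i$ have mean at most $1/G_i$. Consider the process that retains each node of depth $i\in[h]$ independently with probability $G_i^{-2}$. Then $|\mathcal M\cap\mathcal M'|$ is stochastically dominated by the number of leaves whose non-root proper ancestors are all retained.

Define
$$\gamma_{h+1}=2/B,\qquad \gamma_i=G_i^{-2}\big(e^{d_i\gamma_{i+1}}-1\big).$$
By induction from the leaves, the corresponding expectation for the subtree at a node of depth $i$ is at most $1+\gamma_i$. Put $\Lambda_i=w_i^2\gamma_i$. Since $w_1^2=n_1$, we get
$$1+\chi^2(Y)\le e^{\Lambda_1}.$$
By (7),
$$\Lambda_i=V_i^2\Big(\exp\frac{\Lambda_{i+1}}{p^2V_i^2}-1\Big).$$
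We have $p^2\ge1/2$, and $e^x-1\le2x$ on $[0,1]$. Hence
$$\Lambda_{i+1}\le W_i\quad\Longrightarrow\quad\Lambda_i\le4\Lambda_{i+1}.\tag{11}$$

**Part (a).** Take $B=4^{h+1}Q^{14}$. Since $m_h=1$, (6) gives
$$\Lambda_{h+1}\le2Q^{12}/B=4^{-h}/(2Q^2).$$
By (11), $\Lambda_1\le1/(2Q^2)$, so $\chi^2(Y)\le Q^{-2}\le\delta^2$. As $Q=O_\delta(h)$, (8) gives $\log|\Omega|\le h^{(1+o(1))h}\log K$.

**Part (b).** Now $h$ and $Q$ are constants. Take $B=4Q$, so that (8) gives $\log|\Omega|=O_{\delta,r}(\log K)$.

For large $K$ we have $d_h\gamma_{h+1}=m_h\le2\log m_{h-1}$. Since $2\log e<3$ and $m_{h-1}\to\infty$,
$$\Lambda_h\le4W_h^2e^{m_h}\le4^{-h}m_{h-1}^3 .$$
Also $m_{h-1}^3\le W_i$ for all $i\le h-1$. By (11) and (4),
$$\Lambda_1\le m_{h-1}^3\le64\big(\log^{(r+2)}K\big)^3 .$$
Therefore $\chi^2(Y)=o(\log^{(r)}K)$.

This proves Proposition 4, and with it Theorem 1(a), (b) and Theorem 2. ∎

## 5. Linear subpacketization: proof of Theorem 1(c)

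We use the midpoint construction of Ruzsa and Szemerédi, in the form called a non-half-sum disjoint packing in [7]. As in [12], we combine convexity, in the manner of Behrend, with concentration. The new step is to impose a concentration condition at every binary scale.

Put
$$L=\log K,\quad n=\lceil L^{4/5}\rceil,\quad s=\lfloor L/n\rfloor-1,\quad N=2^s+1,\quad \beta=n^{-1/4}\log n .$$
Then $N^n\le K\le4^nN^n$.

For $t\in[s]$ and an integer $a$, define
$$\psi_t(a)=2^{-t}\big|(a\bmod2^t)+\tfrac12-2^{t-1}\big|.$$
This function is convex on each dyadic interval of length $2^t$. If $a,a'$ have the same parity and lie in opposite halves of one such interval, then
$$\tfrac12\big(\psi_t(a)+\psi_t(a')\big)-\psi_t\big(\tfrac{a+a'}2\big)=\min\{\psi_t(a),\psi_t(a')\}.\tag{12}$$
For uniform $a\in\{0,\dots,2^s-1\}$, we have $\Pr[\psi_t(a)\le\beta]\le4\beta$.

Let $A$ be the set of $a\in\{0,\dots,2^s-1\}^n$ such that for every $t\in[s]$:

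1. $\sum_i\psi_t(a_i)$ differs from its mean by less than $\beta^2n/2$;
2. at most $5\beta n$ coordinates have $\psi_t(a_i)\le\beta$.

By Hoeffding's inequality, a union bound over $t$, and $n/N\to0$, the set $A$ has density $1-o(1)$ in $\mathbb Z_N^n$.

Greedily colour $\{0,1\}^n$ with at most $(n+1)^{11\beta n}$ colours, so that distinct words at Hamming distance at most $11\beta n$ get different colours. The *$t$-th bit plane* of $a$ is the vector of its binary digits of weight $2^{t-1}$. Let $c(a)$ record the parity vector of $a$ and the colours of its $s$ bit planes.

**Claim.** If $a,a'\in A$ are distinct and $c(a)=c(a')$, then the integer vector $(a+a')/2$ is not in $A$.

To prove this, take the largest $t$ for which the $t$-th bit planes differ. For every $i$, the numbers $a_i,a_i'$ lie in a common dyadic interval of length $2^t$. They lie in opposite halves for more than $11\beta n$ coordinates. By condition 2, at least $\beta n$ of these coordinates have $\psi_t(a_i)>\beta$ and $\psi_t(a'_i)>\beta$.

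By convexity and (12), the sum in condition 1 at the midpoint is at least $\beta^2n$ below its average over $a$ and $a'$. The midpoint therefore violates condition 1, which proves the claim.

Index the rows and columns by $\mathbb Z_N^n$. In cell $(x,k)$, put the symbol $(x-k,\,c(x+k))$ if $x+k\in A$, and a star otherwise.

Suppose distinct cells $(x,k)$ and $(x',k')$ hold the same symbol. Since $N$ is odd, $a=x+k$ and $a'=x'+k'$ are distinct, and $x+k'=x'+k=(a+a')/2$. By the claim, both $(x,k')$ and $(x',k)$ are stars. So the array is a PDA with memory ratio $o(1)$.

Place $4^n$ copies side by side, using disjoint sets of symbols, and keep $K$ columns. Then $F=N^n\le K$ and
$$R\le4^n\,2^n\,(n+1)^{11\beta ns}=\exp\big(O(L^{4/5}\log^2L)\big).\qquad∎$$

## 6. The exact limit of the framework: proof of Theorem 3

In [5, Construction 1], the rows form a nonempty set $\mathcal F\subseteq\mathbb Z_q^m$. The columns are the pairs $(T,b)$ with $T\subseteq[m]$, $|T|=t$ and $b\in\mathbb Z_q^T$. A cell is non-star when its row $f$ differs from $b$ at every position of $T$. Its symbol consists of the word $e$ obtained by overwriting $f|_T$ with $b$, together with the occurrence number of $e$ in that column.

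Let $N_T(e)$ be the number of rows that differ from $e$ exactly on $T$. Then
$$S=\sum_e\max_TN_T(e),\qquad\text{and}\qquad \sum_eN_T(e)=F(q-1)^t\ \text{ for every }T .$$
Hence $R=(q-1)^t$ forces the function $N_T$ to be independent of $T$.

Let $\varphi$ be a character of $\mathbb Z_q^m$ that is nontrivial exactly on the coordinates in $U$. Then
$$\sum_eN_T(e)\varphi(e)=(-1)^{|T\cap U|}(q-1)^{t-|T\cap U|}\sum_{f\in\mathcal F}\varphi(f).$$
Suppose $U$ is neither empty nor all of $[m]$. Since $0<t<m$, there are two sets $T$ whose intersections with $U$ differ in size by one. Their multipliers are nonzero and have opposite signs, so $\sum_{f\in\mathcal F}\varphi(f)=0$.

By Fourier inversion, $\mathcal F$ projects uniformly onto any $m-1$ coordinates. Thus $q^{m-1}$ divides $F$. The value $F=q^{m-1}$ is attained by [5, Theorem 6]. ∎
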